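\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
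\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title[Faltings' theorem at a single prime]{Faltings' theorem at a single ordinary prime\\ for abelian surfaces and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian surface over a number field with geometric endomorphism ring $\Z$. Let $v\mid p$ be a place of good ordinary reduction whose special fibre is not geometrically isogenous to a square. We prove that only the scalars commute with the decomposition group at $v$ on the $p$-adic Tate module of $A$. We obtain the analogous result for K3 surfaces. Both follow from a transcendence theorem for $p$-adic periods on orthogonal Shimura varieties.
\end{abstract}

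\maketitle

\section{Introduction}

Consider an abelian variety $A$ over a number field $k$, a prime $p$, and the representation
\[
\rho_{A,p}\colon \Gal(\bar k/k)\to \GL(V_p)
\]
on the rational Tate module. Write $\mathcal G_p$ for the Zariski closure of its image. By Faltings' theorem \cite{Fal}, the commutant of $\mathcal G_p$ is $\End(A)\otimes\Q_p$. The group itself is increasingly well understood. Gallese and Lombardo \cite{GL} describe it for CM abelian varieties, components included, in terms of periods. A proof of the Mumford--Tate conjecture has also been announced \cite{OAI}; we know it only through its citation in \cite{Xiang}, and we do not use it.

This paper concerns the local form of the problem. Fix a place $v\mid p$, with decomposition group $\Gamma_v$, and let $\mathcal G_v\subseteq\mathcal G_p$ be the Zariski closure of $\rho_{A,p}(\Gamma_v)$. At an ordinary place $\mathcal G_v$ is solvable, and knowing $\mathcal G_p$ does not determine its unipotent radical. The basic question is whether $\mathcal G_v$ is still large enough for Faltings' theorem to hold. The following cases are known.
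\begin{itemize}
\item For an elliptic curve, $V_p$ splits under $\Gamma_v$ only if the curve has complex multiplication \cite[IV, A.2.4]{Serre}.
\item For non-CM abelian varieties with real multiplication, the two-dimensional constituents of $V_p$ are indecomposable under $\Gamma_v$, by Hida \cite{Hida} and Zhao \cite{Zhao}. This is the weight two case of a question of Greenberg; see \cite{GV}.
\item For Mumford's fourfolds the answer is negative (Example~\ref{ex:mumford}).
\end{itemize}

\subsection*{Main result}
We answer the question for the group $\mathrm{GSp}_4$ and for orthogonal groups in an odd number of variables.

\begin{theorem}\label{thm:surfaces}
Let $A/k$ be an abelian surface with $\End(A_{\bar k})=\Z$. Let $v\mid p$ be a place of good ordinary reduction, and assume that the reduction is not geometrically isogenous to the square of an elliptic curve. Then
\[ \End_{\Gamma_v}(V_p)=\Q_p .\]
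In particular, $V_p\otimes\Qb_p$ is an indecomposable representation of $\Gamma_v$.
\end{theorem}

\begin{theorem}\label{thm:k3}
Let $X/k$ be a K3 surface whose rational transcendental Hodge structure $L$ has endomorphism algebra $\Q$ and dimension $N\ge5$. Let $v\mid p$ be a place of good ordinary reduction at which the geometric Picard number increases by at most one. Then every self-adjoint $\Gamma_v$-endomorphism of $L\otimes\Q_p$ is a scalar. If $N$ is odd, then $\End_{\Gamma_v}(L\otimes\Q_p)=\Q_p$.
\end{theorem}

There is no condition on $p$ or on the ramification of $k$, so both statements hold for all open subgroups of $\Gamma_v$. After a finite extension of $k$, the hypotheses on $v$ hold for a set of places of density one \cite{Sawin,BZ,Charles}.

The two theorems rest on a statement about periods. Fix embeddings of $\Qb$ into $\C$ and $\C_p$. Let $L$ be a rational quadratic space of signature $(N-2,2)$, with $N\ge5$, and let $\Sh_L$ be a Shimura variety for $\SO(L)$ of neat level. A point $x\in\Sh_L(\Qb)$ gives a Hodge structure $L_x$ of weight zero, a $p$-adic representation $L_{x,p}$, and a de Rham space $L_{x,\dR}$ over $\Qb$ with an isotropic Hodge line $\omega_x$. We call $x$ \emph{generic} if its Mumford--Tate group is $\SO(L)$.

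\begin{definition}
Let $x$ be $p$-adically close to $y\in\Sh_L(\Qb)$. Its \emph{period} relative to $y$ is the line $\varpi(x)\subset L_{y,\dR}\otimes\C_p$ obtained from $\omega_x$ by parallel transport for the Gauss--Manin connection.
\end{definition}

Let $F$ be a totally real field, $\sigma\colon F\to\Qb$ an embedding, and $Y\subset L_y\otimes F$ an $F$-stable rational sub-Hodge structure. Hodge classes of abelian type are absolute Hodge \cite{Del82}. Hence $Y_\sigma=Y\otimes_{F,\sigma}\C$ comes from a $\Qb$-subspace $Y_{\dR}\subset L_{y,\dR}$.

\begin{theorem}\label{thm:periods}
Suppose that $Y\ne0$ and $\omega_y\perp Y_{\dR}$. Then $y$ has a $p$-adic neighbourhood in which no generic point $x\in\Sh_L(\Qb)$ satisfies $\varpi(x)\perp Y_{\dR}$.
\end{theorem}

\begin{proof}[Proof of the three theorems]
In Section~\ref{sec:enlarge} we map $\Sh_L$ to a larger Shimura variety. If a point $x$ as in Theorem~\ref{thm:periods} exists, Proposition~\ref{prop:aux} gives a non-zero modular form of small weight with zeros of high order on part of the Hecke orbit of $x$. Proposition~\ref{prop:zero} shows that there is no such form. This proves Theorem~\ref{thm:periods}. The other two theorems are deduced from it in Section~\ref{sec:reduce}.
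\end{proof}

\begin{remark}
We determine the commutant of the local monodromy group, but not the group itself (see Example~\ref{ex:ST}). For even $N$ we do not exclude a splitting into two isotropic summands. The method does not reach generic abelian threefolds.
\end{remark}

\subsection*{Method}
The key observation is that adding a large definite summand to $L$ forces the Hecke translates of $y$ onto few compact special cycles. They then impose far fewer conditions on modular forms than the translates of a generic point do.

Several ingredients have precedents. Adding a definite summand is a standard device for orthogonal Shimura varieties \cite{MP}. Hecke translates are used for transcendence in \cite{BDGP}. Our zero estimate combines Philippon's chain argument \cite{Phi} with the use of degrees and monodromy of Hecke translates by Edixhoven and Yafaev \cite{EY}.

\subsection*{Notation}
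The following notation is in force from Section~\ref{sec:enlarge} on.
\begin{itemize}
\item $n=[F:\Q]$, and $m\ge 6nN^3$ is an integer such that $r=N+m$ is odd. We put $e=r-2$.
\item $M$ is $\Q^m$ with the sum of squares, $W=(L\oplus M)\otimes F$, and $G=\Res_{F/\Q}\SO(W)$.
\item $h$ is an integer tending to infinity, and $C$ denotes positive constants independent of $h$.
\item Subvarieties are closed and geometrically irreducible.
\end{itemize}

\section{Reducing to periods}\label{sec:reduce}

In this section we assume Theorem~\ref{thm:periods}, and we take $v$ to be induced by $\Qb\subset\C_p$. We may enlarge $k$ freely, since this only enlarges the commutants in question.

A point $x\in\Sh_L(\Qb)$ has a Kuga--Satake variety $A$, and $L_x\subset\End \mathrm H_1(A)$ compatibly with the realizations and their comparison isomorphisms \cite{Del72,And96,Bla}. We call $x$ \emph{ordinary} if $A$ has potentially good ordinary reduction $\bar A$ at $v$. Write $\pi$ for the Frobenius endomorphism of $\bar A$.

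\begin{lemma}\label{lem:limit}
Let $x$ be generic and ordinary. After enlarging $k$ and shrinking the level, there are
\begin{enumerate}
\item a CM point $y$ such that $\pi$ acts on $L_y$ through its Mumford--Tate group;
\item an identification $L_{x,\dR}\otimes\C_p=L_{y,\dR}\otimes\C_p$ compatible with crystalline Frobenius;
\item generic algebraic points $x_j$, for infinitely many $j$, which converge $p$-adically to $y$ and satisfy $\varpi(x_j)=\pi^j\omega_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inertia acts by the cyclotomic character on the Tate module of the connected part of $A[p^\infty]$, and trivially on the quotient. A maximal torus of its Zariski closure gives a cocharacter $\nu$ of $\GSpin(L)_{\Q_p}$ splitting this filtration. After an isogeny we may assume that $T_pA$ is graded by $\nu$. For a small level fixing this lattice, the $\GSpin(L)$ Shimura variety has a finite map to a moduli space of polarized abelian varieties with prime-to-$p$ level structure.

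Let $q_v$ be the size of the residue field, and put $A_j=A/A[q_v^j]^0$. This is the Hecke translate of $A$ by $\nu(q_v^{-j})$, so it defines a generic algebraic point $x_j$. The isogeny $A\to A_j$ reduces to $\pi^j$, and the Serre--Tate parameters of $A_j$ are the $q_v^j$-th powers of those of $A$ \cite{Katz}. Along a subsequence, the $A_j$ therefore converge to the canonical lift $A^{\rm can}$ of $\bar A$. By finiteness, a further subsequence converges in the Shimura variety to a point above $A^{\rm can}$. Let $y$ be its image in $\Sh_L$.

The variety $A^{\rm can}$ has complex multiplication and $\pi$ lifts to it. A power of $\pi$ is the image of a Frobenius element, so some power lies in the Mumford--Tate group \cite{Del82}. Enlarging $k$ gives (1).

The de Rham homology of each lift of $\bar A$ is identified with the crystalline homology of $\bar A$, and these identifications are horizontal \cite{BO}. Near $y$ they preserve the horizontal subbundle $L_{\dR}$. The isogeny $A\to A_j$ respects $L_{\dR}$ and the Hodge filtration, and it acts on crystalline homology as $\pi^j$. This gives (2) and (3).
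\end{proof}

Write $L_y=L^1\oplus L^{\rm tr}$, where $L^1$ is the space of Hodge classes. Then $\pi$ is the identity on $L^1$. The Hodge structure $L^{\rm tr}$ is irreducible, and its endomorphism algebra is a CM field whose complex conjugation is the adjoint \cite{Zar83}.

Since $\bar A$ is ordinary, exactly one eigenvalue of $\pi$ on $L_y$ has positive valuation, and that eigenvalue is simple. So every power of $\pi$ has irreducible characteristic polynomial on $L^{\rm tr}$. Thus the eigenvalues on $L^{\rm tr}$ are distinct, have complex absolute value one, and are not roots of unity.

\begin{proposition}\label{prop:local}
Let $x$ be generic and ordinary, with $\dim L^1\le1$. Every self-adjoint element of $\End_{\Gamma_v}(L_{x,p})$ is a scalar. If $N$ is odd, every element is a scalar.
\end{proposition}

\begin{proof}
Let $\alpha$ be an eigenvalue of $\pi$ on $L_y$, and let $P_\alpha\subset L_{y,\dR}$ be the sum of the eigenspaces for $\alpha$ and $\alpha^{-1}$. It is the space $Y_{\dR}$ attached to
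\[ F=\Q(\alpha+\alpha^{-1}),\qquad Y=\ker\bigl(\pi+\pi^{-1}-\alpha-\alpha^{-1}\bigr).\]
If $\omega_x\perp P_\alpha$, then $\varpi(x_j)\perp P_\alpha$ for all $j$, and $\omega_y\perp P_\alpha$ in the limit. This contradicts Theorem~\ref{thm:periods}. So $\omega_x$ has a non-zero component in each of the mutually orthogonal spaces $P_\alpha$.

Let $u\in\End_{\Gamma_v}(L_{x,p})$. Its crystalline realization commutes with $\pi$, whose eigenvalues are distinct, so it is diagonal. It also preserves the line $\omega_x$.

If $u$ is self-adjoint, its realization acts on each $P_\alpha$ by a scalar, which must be its eigenvalue on $\omega_x$. The realization is faithful and preserves traces, so $u=\operatorname{tr}(u)/N$.

If $N$ is odd, then $\dim L^1=1$. A skew-adjoint $u$ kills $P_1$, so its eigenvalue on $\omega_x$ is zero. On every other $P_\alpha$ it has two opposite eigenvalues, one of which is then zero. Hence $u=0$.
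\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k3}]
After a Tate twist and a change of sign of the form, $L$ defines a generic point $x$ \cite{Zar83}. Inertia at $v$ acts trivially on $L\otimes\Q_\ell$ for $\ell\neq p$, so the Kuga--Satake variety has potentially good reduction. Its Newton cocharacter is determined by that of $L$, so $x$ is ordinary. By the Tate conjecture for ordinary K3 surfaces \cite{Nyg}, $\dim L^1$ is the increase of the Picard number. Now apply Proposition~\ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
The Mumford--Tate group of $A$ is $\mathrm{GSp}_4=\GSpin(L)$, where $L$ is the primitive part of $\mathrm H^2(A)(1)$. So $L$ defines a generic point $x$ with $N=5$, whose Kuga--Satake variety is isogenous to a power of $A$. We have $\dim L^1=1$ unless the ratio of the two unit roots of Frobenius is a root of unity, and in that case the reduction is geometrically isogenous to a square.

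Thus $\End_{\Gamma_v}(L_{x,p})=\Q_p$. It follows that neither $L_{x,p}$ nor $\wedge^2L_{x,p}$ has a non-zero invariant. Finally, $\End(V_p)=\Q_p\oplus L_{x,p}\oplus\wedge^2L_{x,p}$.
\end{proof}

\section{Enlarging the Shimura variety}\label{sec:enlarge}

Fix $y$, $F$, $\sigma$ and $Y$ as in Theorem~\ref{thm:periods}. The group $G$ is adjoint. Its Hermitian domain is a product $\cD=\prod_\tau\cD_\tau$ over the real embeddings of $F$, and each $\cD_\tau$ is open in the $e$-dimensional quadric of isotropic lines in $(L\oplus M)_\C$.

Choose a prime $\ell\ne2,p$ that splits completely in $F$ and at which $L\oplus M$ has a self-dual lattice $\Lambda$. Fix a place $\lambda\mid\ell$ of $F$, and put $G_\lambda=\SO(W_\lambda)$ and $K_\lambda=\SO(\Lambda)$. Choose a neat level $K=K^\lambda K_\lambda$.

Shrinking the level of $\Sh_L$ does not affect the theorem, so we may assume that $\SO(L)\subset G$ induces a morphism $\Sh_L\to\Sh_K(G)$. We use the same letters for points and their images. Write $y=[z_1,g_1]$, which identifies $L_y$ with $L$. Let $S$ be the connected component of $\Sh_K(G)$ through $y$. It has dimension $ne$.

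We use canonical models of Shimura varieties and of their automorphic bundles with connection \cite{Milne}, and we take $k$ large enough to define all fixed data. The Baily--Borel compactification $\bar S$ is normal, and its boundary has codimension at least two. Let $\cL$ be a power of the canonical bundle that is very ample on $\bar S$. Degrees of subvarieties are degrees of their closures with respect to $\cL$. A basis $X_0,\dots,X_R$ of sections gives a metric $|f|_w/\max_i|X_i|_w$ on $\cL$ at each place $w$ of $k$. We write $\|\cdot\|_w$ for the supremum norms on powers of $\cL$.

The fibres of $\cD\to\cD_\sigma$ define a foliation $\cF$ on $S$ of rank $(n-1)e$. It is algebraic, being the kernel of the $\sigma$-component of the Kodaira--Spencer map. The \emph{$\cF$-order} of a section at a point is the order of vanishing of its restriction to the leaf through that point.

\subsection{The Hecke correspondence}
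Write $\Lambda=U\oplus U^0\oplus U^-$, where $U$ and $U^-$ are dual isotropic summands of rank $N$, orthogonal to $U^0$. Let $q$ be a large even power of $\ell$, to be fixed in Proposition~\ref{prop:expand}. Let $a\in G_\lambda$ act on the three summands by $q$, $1$ and $q^{-1}$.

Since $a$ comes from the spin group, its Hecke correspondence preserves $S$. We denote it by
\[ T\colon\quad S\xleftarrow{\ p_1\ }S'\xrightarrow{\ p_2\ }S .\]
Here $S'$ has level $K_\lambda\cap aK_\lambda a^{-1}$ at $\lambda$, and $p_2$ is right translation by $a$. Both maps are finite \'etale of the same degree $\deg T$, they preserve $\cF$, and they extend to the compactifications. The correspondence is symmetric, because $a^{-1}$ is $K_\lambda$-conjugate to $a$. The isomorphism $p_1^*\cL\simeq p_2^*\cL$ also extends. It therefore changes the metrics by bounded factors, equal to $1$ at almost all places.

Let $f$ be a section of $\cL^D$. Pulling it back through the local branches of $T^h$ gives $(\deg T)^h$ local sections of $\cL^D$. We call them the \emph{$h$-branches} of $f$. At a place $w$ they are bounded by
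\begin{equation}\label{eq:branch}
C_w^{hD}\,\|f\|_w ,\qquad\text{with $C_w=1$ for almost all $w$.}
\end{equation}

\subsection{The polydisc}
Put $\cD'=\{z\in\cD: z_\sigma\perp Y_\sigma\oplus M\}$. This submanifold contains $z_1$ and has codimension $m+\dim_FY$.

\begin{lemma}\label{lem:disc}
The formal germ of $\cD'$ at $y$ is defined over $k$. There are a closed polydisc $\B\subset S_{\C_p}$ centred at $y$ and a coordinate subpolydisc $\B'$ with this germ, such that:
\begin{enumerate}
\item $\B'$ is a union of leaves of $\cF|_\B$;
\item $\B'$ contains every point $x$ of $\Sh_L$ close enough to $y$ with $\varpi(x)\perp Y_{\dR}$;
\item for all $h$, the $h$-branches of any section are single-valued on $\B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parallel transport of the $n$ Hodge lines identifies the formal completion of $S$ at $y$ with that of a product of $n$ quadrics. This identification is defined over $k$, and it converges near $y$ both over $\C$ and over $\C_p$. Under it, $\cD'$ is given by orthogonality of the $\sigma$-coordinate to $Y_{\dR}\oplus M$, and the leaves are the fibres of that coordinate. This proves everything except (3).

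Shrink $\B$ so that the cover of principal level $\lambda$ splits over it. The rest of the $K_\lambda$-tower is pro-$\ell$. A closed polydisc over $\C_p$ has trivial Picard group and $\ell$-divisible unit group, so it has no connected cyclic cover of degree $\ell$. Hence the whole tower splits.
\end{proof}

\section{Constructing the auxiliary form}

From now on we set
\[ D=q^{(N-1/2)h},\qquad J=h^2D .\]
We write $p\B'$ for the polydisc $\B'$ shrunk by the factor $p$.

\begin{proposition}\label{prop:aux}
Let $x\in S(k)$ lie in $p\B'$. For all large $h$ there is a non-zero section $f$ of $\cL^D$ whose $h$-branches all have $\cF$-order at least $D$ at $x$.
\end{proposition}

Let $E\subset \mathrm H^0(\bar S,\cL^D)$ consist of the sections whose $h$-branches, restricted to $\cD'$, all vanish to order at least $J$ at $y$. This subspace is defined over $k$, since $y$, $T$ and the germ of $\cD'$ are. There are roughly $q^{Nmh}$ branches. The next lemma shows that they count as only about $q^{(N-1)mh}$.

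\begin{lemma}\label{lem:rank}
We have $\codim E\le C\,q^{(N-1)rh}J^{ne-m}$.
\end{lemma}

\begin{proof}
We work over $\C$. At $\sigma$ the space $Y$ is positive definite. So $H=\Res_{F/\Q}\SO(Y\oplus M_F)$ is anisotropic, and $H(\R)^+$ preserves $\cD'$. At each real place, the sub-Hodge structure $Y$ either contains the negative plane of $z_1$ or is orthogonal to it. Hence $\cD_H=H(\R)^+z_1$ is a complex submanifold of $\cD'$.

Write $g_1=g_1^\lambda g_{1,\lambda}$. For $g\in G_\lambda$, let $f_g$ be the pullback of $f$ under $z\mapsto[z,g_1^\lambda g]$, where $f$ is extended by zero outside $S$. Let $v_1,\dots,v_s$ be a basis of $Y^\perp\subset L_F$, so that $s\le N-1$. The $h$-branches of $f$ at $y$ are among the $f_g$ with $g$ in
\[ \Sigma=\{g\in G_\lambda:\ \|g^{-1}v_i\|\le Cq^h\text{ for all }i\},\]
where the norm is the one defined by $\Lambda$. This set is left $H_\lambda$-invariant and right $K_\lambda$-invariant.

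\emph{Step 1: a volume bound.} The map $g\mapsto(g^{-1}v_i)_i$ identifies $H_\lambda\backslash G_\lambda$ with the fibre of the Gram map on $W_\lambda^s$ over a non-degenerate matrix $Q$. The invariant measure is the fibre measure of this map. The group $\GL_s(\Z_\ell)$ preserves the ball of radius $Cq^h$ in $W_\lambda^s$. So the fibres over the open orbit of $Q$ all meet this ball in sets of the same volume. By Fubini's theorem,
\[ \vol(H_\lambda\backslash \Sigma)\le Cq^{srh}.\]

\emph{Step 2: a fundamental set.} Let $\Gamma_H$ be the group of elements of $H(\Q)\cap H(\R)^+$ that lie in $g_1^\lambda K^\lambda(g_1^\lambda)^{-1}$ away from $\lambda$. Since $H$ is anisotropic, $H(\R)^+\times H_\lambda=\Gamma_H(\Omega_\infty\times\Omega_\lambda)$ for compact sets $\Omega_\infty$ and $\Omega_\lambda$.

Choose representatives $g_\alpha$ for $H_\lambda\backslash \Sigma/K_\lambda$, and put $H_\alpha=H_\lambda\cap g_\alpha K_\lambda g_\alpha^{-1}$. The maximal compact subgroups of $H_\lambda$ form finitely many conjugacy classes, so we may arrange that all $H_\alpha$ lie in one fixed compact set. Then $\Sigma_0=\bigcup_\alpha\Omega_\lambda g_\alpha K_\lambda/K_\lambda$ satisfies
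\[ \#\Sigma_0\le C\sum_\alpha\vol(H_\alpha)^{-1}\le C\vol(H_\lambda\backslash \Sigma)\le Cq^{(N-1)rh}.\]
Every $\Gamma_H$-orbit in $\cD_H\times \Sigma/K_\lambda$ meets $\Omega_\infty z_1\times \Sigma_0$.

\emph{Step 3: the Schwarz lemma.} We follow the classical argument of Poincar\'e and Siegel. Fix finitely many small coordinate balls in $\cD_H$ whose concentric balls of half the radius cover $\Omega_\infty z_1$. Require $f_g|_{\cD'}$ to vanish to order $C_1J$ at every centre, for every $g\in \Sigma_0$. These are at most $C\,\#\Sigma_0\,J^{ne-m}$ linear conditions. We claim that they force $f\in E$ if the constant $C_1$ is large.

Otherwise the least order $j$ of vanishing along $\cD_H$ of the $f_g|_{\cD'}$, for $g\in \Sigma$, is less than $J$. The terms of order $j$ form a non-zero holomorphic section of $\cL^D\otimes\operatorname{Sym}^j\mathcal N^\vee$ on $\cD_H\times \Sigma/K_\lambda$, where $\mathcal N$ is the normal bundle of $\cD_H$ in $\cD'$. For $H(\R)^+$-invariant metrics, the norm of this section is $\Gamma_H$-invariant. It therefore attains its maximum at a pair $(z,g)$ with $g\in \Sigma_0$ and $z$ in one of the smaller balls.

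The section vanishes to order at least $(C_1-1)J$ at the centre of that ball. By the Schwarz lemma, the maximum is at most $C^{D+j}2^{-(C_1-1)J}$ times itself, with $C$ independent of $C_1$. This is absurd for large $C_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aux}]
Choose at least $D^{ne}/C$ linearly independent monomials of degree $D$ in the $X_i$. Let $\mathcal M$ be their span over the integers of $k_v$, and put $\mathcal M_0=\mathcal M\cap(E\otimes k_v)$. We have $(N-\frac12)m>(N-1)r$. So by Lemma~\ref{lem:rank}, the rank of $\mathcal M/\mathcal M_0$ is an exponentially small fraction of the rank of $\mathcal M$.

The box principle now gives a non-zero $f\in\mathcal M_0+p^J\mathcal M$ whose coefficients are rational integers of absolute value at most $2^D$. By \eqref{eq:branch}, Lemma~\ref{lem:disc}(3) and the $p$-adic Schwarz lemma, every $h$-branch of $f$ is bounded on $p\B'$ by $C^{hD}p^{-J}$.

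Let $\Psi_i$ be the $i$-th elementary symmetric function of the $h$-branches, for $1\le i\le(\deg T)^h$. It is a global section of $\cL^{iD}$ defined over $k$. After enlarging finitely many of the constants $C_w$, we have
\[ \|\Psi_i\|_w\le C_w^{ihD}\quad\text{for all $w$},\qquad |\Psi_i|_v\le C^{ihD}p^{-iJ}\quad\text{on }p\B'.\]

Suppose that $\Psi_i$ has $\cF$-order $t<iD$ at $x$. We may assume $X_0(x)\neq0$. Fix vector fields over $k$ that span $\cF$ near $x$. Some product of $t$ of them, applied to $\Psi_i/X_0^{iD}$, takes a non-zero value $\beta\in k$ at $x$.

We bound $\beta$ by Cauchy's inequalities on fixed neighbourhoods of $x$. At almost all places these are the residue discs of a smooth model. Since $\log t\le Ch$ when $t>0$, we obtain $|\beta|_w\le C_w^{ihD}$, for new constants that are again $1$ almost everywhere. At $v$ we use a neighbourhood of $x$ in its leaf, which lies in $p\B'$. This gains the factor $p^{-iJ}$. The product formula gives $J\le ChD$, which is false for large $h$.

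Thus each $\Psi_i$ has $\cF$-order at least $iD$ at $x$. The order is a valuation on the local ring of the leaf. Hence every root of the monic polynomial with coefficients $\pm\Psi_i$ has order at least $D$.
\end{proof}

\section{Expanding subvarieties}

Fix a generic point $x$ of $\Sh_L$ whose image lies in $S$. A subvariety $Z\subsetneq S$ is \emph{relevant} if it meets $\bigcup_jT^jx$. The \emph{neighbours} of $Z$ are the components of $p_2p_1^{-1}Z$. They have the same dimension as $Z$, and they are relevant if $Z$ is.

\begin{proposition}\label{prop:expand}
Put $\mu=m-N-1$. If $q$ is large enough, the following holds. Let $\mathscr A$ be a finite set of relevant subvarieties, and let $T\mathscr A$ be the set of their neighbours. Then
\[ \sum_{Z\in T\mathscr A}\deg Z\ \ge\ q^{\mu}\sum_{Z\in\mathscr A}\deg Z .\]
If all members of $\mathscr A$ have codimension at least $nN$, then $q^\mu$ can be replaced by $q^{N\mu}$.
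\end{proposition}

Let $S_\infty$ be the Shimura variety of $G$ with level $K^\lambda$ and infinite level at $\lambda$. It is a $K_\lambda$-torsor over $\Sh_K(G)$, and $G_\lambda$ acts on it on the right. Given $Z$, choose an irreducible component $\tilde Z$ of its preimage, and let $\Delta\subset G_\lambda$ be the stabilizer of $\tilde Z$.

For $1\le s\le N$, let $R_s\subset\wedge^sW_\lambda\otimes\wedge^sW_\lambda$ be the span of the tensors $u\otimes u$, where $u=u_1\wedge\dots\wedge u_s$ and the $u_i$ span an isotropic subspace. It is generated by a highest weight vector, so it is an irreducible representation of $G_\lambda$.

\begin{lemma}\label{lem:stab}
If $Z$ is relevant, then $\Delta$ has a non-zero bounded orbit in $R_1$ or in $R_N$. If $\codim Z\ge nN$, it has one in $R_N$.
\end{lemma}

\begin{proof}
The conclusion is invariant under conjugation of $\Delta$. After translating $\tilde Z$, we may assume that it contains $[\mathcal Z,g_0]$, where $g_{0,\lambda}=1$ and $\mathcal Z\subset\cD$ is an analytic component of the preimage of $Z$. We choose $\mathcal Z$ through a point $z_0$ with Mumford--Tate group $\SO(L)$.

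\emph{Step 1: $\Delta$ preserves $W_{1,\lambda}$ for a subspace $W_1=L_F\oplus M_1$ with $M_1\subset M_F$.} If $Z$ is a point, then $\Delta$ consists of elements of $G(\Q)$ fixing $z_0$. These commute with $\SO(L)$, and we take $W_1=L_F$.

Suppose $\dim Z>0$. Let $G_1\supset\SO(L)$ be the generic Mumford--Tate group on $\mathcal Z$. The points of $\mathcal Z$ are $G_1(\R)$-conjugate to $z_0$, so $G_1$ is the normal closure of $\SO(L)$ in $G_1$. Since $N\geq5$, the summands in
\[ \so(W)=\so(L_F)\oplus(L_F\otimes M_F)\oplus\so(M_F)\]
are the isotypic components for $\SO(L)$. So a subalgebra containing $\so(L_F)$ meets the middle summand in $L_F\otimes M_1$ for some $M_1$, and the ideal generated in it by $\so(L_F)$ is $\so(W_1)$.

It follows that $G_1$ lies in $\Res_{F/\Q}\SO(W_1)$ and surjects onto each of its $n$ geometric factors. Galois permutes these factors transitively, so $G_1$ is almost $\Q$-simple.

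The monodromy group of $Z$ is infinite, and the identity component of its Zariski closure is normal in $G_1$ \cite{And92}. This component is therefore $G_1$. The open subgroup $\Delta\cap K_\lambda$ of $\Delta$ is the $\lambda$-adic closure of the monodromy group. Its Lie algebra is a non-zero ideal of $\so(W_{1,\lambda})$, so
\begin{equation}\label{eq:lie}
\operatorname{Lie}\Delta=\so(W_{1,\lambda}).
\end{equation}
As $\Delta$ normalizes its Lie algebra, it preserves $W_{1,\lambda}$.

\emph{Step 2: an invariant vector.} Let $c=\dim W_1^\perp$, and let $\varepsilon$ be the orthogonal projector onto $W_1$. We claim that $\Delta$ fixes a non-zero vector of $R_s$ whenever $s\le\min(N,c)$. Take the orthogonal projection of $\wedge^s\varepsilon$ to $R_s$. Its pairing with $u\otimes u$ is $\det\langle\varepsilon u_i,u_j\rangle$. Over $\Qb_\ell$, this equals $1$ for $u_i=w_i+\sqrt{-1}\,w_i'$, where $(w_i)$ and $(w_i')$ are orthonormal families in $W_1$ and $W_1^\perp$. This proves the claim, and it proves the lemma when $c\ge N$.

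\emph{Step 3: the case $c<N$.} Here $\dim Z>0$, and $W_{1,\lambda}$ has Witt index at least $N$. If the image of $\Delta$ in $\mathrm O(W_{1,\lambda})$ is bounded, take the orbit of $u\otimes u\in R_N$ with all $u_i\in W_{1,\lambda}$.

Otherwise this image is open, by \eqref{eq:lie}, and unbounded. Let $G^+$ be the image of $\Spin(W_{1,\lambda})$. By theorems of Tits, $G^+$ is simple modulo its centre and its proper open subgroups are bounded \cite{Prasad,PR}. So the image of $\Delta$ contains $G^+$. Then $\Delta\cap G^+$ is open and normal in $G^+$, whence $G^+\subset\Delta$.

It follows that $\tilde Z$ contains $[\gamma z_0,g_0]$ for every $\gamma\in\Spin(W_1)(F)$ whose image lies in $g_0K^\lambda g_0^{-1}$ away from $\lambda$. By strong approximation \cite{PR}, such $\gamma$ are dense in $\Spin(W_1)(F\otimes\R)$. Therefore $\codim Z\le nc<nN$. Since $Z\ne S$ we have $c\ge1$, and Step 2 applies with $s=1$.
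\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:expand}]
It suffices to treat the case where every member of $\mathscr A$ is the image of a translate $\tilde Zg$ of one $\tilde Z$. Let $\Xi\subset R_s$ be the bounded orbit given by Lemma~\ref{lem:stab}. The set $g^{-1}\Xi$ depends only on $\tilde Zg$. In this proof, constants are independent of $q$ and $Z$.

Use the norm defined by $\Lambda$, and write $\|\Xi\|$ for its maximum on $\Xi$. Let $\pr$ be the projection onto the graded piece $\wedge^sU\otimes\wedge^sU$. For $0\neq\xi\in R_s$, irreducibility shows that $\pr(\kappa^{-1}\xi)\ne0$ for almost every $\kappa\in K_\lambda$. By compactness there is a constant $c_0\le1$, a power of $\ell$, such that
\begin{equation}\label{eq:half}
\|\pr(\kappa^{-1}\xi)\|\ge c_0\|\xi\|\quad\text{for $\kappa$ in a set of measure at least $1/2$.}
\end{equation}
Put $q'=c_0q$. Call a bounded set $\Xi'$ \emph{aligned} if $\|(1-\pr)\Xi'\|\le\|\Xi'\|/q'$.

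An \emph{edge} is the image in $S'$ of some $\tilde Zg$. Call it \emph{outgoing} if $(ga)^{-1}\Xi$ is aligned. This is well defined, because $K_\lambda\cap a^{-1}K_\lambda a$ preserves $U$ modulo $q$. We count the degrees of outgoing edges in two ways.

\emph{Edges leaving a subvariety.} Let $Z_1$ be the image of $\tilde Zg$. The components of $p_1^{-1}Z_1$ are the images of the $\tilde Zg\kappa$, for $\kappa\in K_\lambda$. Their degrees add up to $\deg T\deg Z_1$, and they are proportional to the measures of the corresponding sets of $\kappa$.

The element $a^{-1}$ multiplies norms by $q^{2s}$ on $\wedge^sU\otimes\wedge^sU$, and by at most $q^{2s-1}$ on the other graded pieces. So by \eqref{eq:half}, the outgoing edges in $p_1^{-1}Z_1$ have total degree at least $\frac12\deg T\deg Z_1$.

\emph{Edges entering a subvariety.} Let $Z_2$ be the image of $\tilde Zg'$. The components of $p_2^{-1}Z_2$ are the images of the $\tilde Zg'\kappa a^{-1}$. Take an element of $g'^{-1}\Xi$ of maximal norm, and rescale it to a primitive tensor $\xi$. If $\kappa$ gives an outgoing edge, then
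\begin{equation}\label{eq:in}
\kappa^{-1}\xi\in\wedge^sU\otimes\wedge^sU\pmod{q'}.
\end{equation}

To bound the measure of this set of $\kappa$, we may assume after a translation that $\xi\in\wedge^sU\otimes\wedge^sU$. Contracting $\xi$ with $2s-1$ integral covectors in various ways gives vectors $u_1,\dots,u_s\in U$ that are independent modulo $\ell$. Condition \eqref{eq:in} forces $\kappa^{-1}u_i\in U$ modulo $q'$.

By Witt's theorem, $K_\lambda$ is transitive on primitive isotropic $s$-frames. Modulo $q'$ there are at least $q'^{\,sr-s(s+1)/2}/C$ such frames, and at most $q'^{\,sN}$ of them lie in $U$. So \eqref{eq:in} has measure at most $Cq^{-s(m-N)}$.

Comparing the two counts gives
\[ \tfrac12\sum_{Z\in\mathscr A}\deg Z\le Cq^{-s(m-N)}\sum_{Z\in T\mathscr A}\deg Z .\]
We conclude by taking $q\ge 2C$ with $q'>1$.
\end{proof}

\section{Counting zeros}

\begin{proposition}\label{prop:zero}
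Let $x$ be generic. For large $h$, no non-zero section of $\cL^D$ has all its $h$-branches of $\cF$-order at least $D$ at $x$.
\end{proposition}

Put $\theta=\lfloor D/((h+2)(ne+1))\rfloor$. For a subvariety $Z$, let $\phi(Z)$ be the generic dimension of $T_zZ\cap\cF_z$. Define the \emph{mass} of $Z$ by
\[ \Phi(Z)=\deg Z\cdot D^{\dim Z}\,\theta^{-\phi(Z)} .\]
Neighbours have the same $\phi$, so Proposition~\ref{prop:expand} holds with $\Phi$ in place of the degree. From $\theta\le D$ and $\phi(Z)\le\min(\dim Z,(n-1)e)$ we get
\begin{equation}\label{eq:mass}
\Phi(Z)\ge\max\bigl(1,\,D^{e-\codim Z}\bigr),\qquad \Phi(S)\le h^CD^e .
\end{equation}

\subsection{Multiplicities along the foliation}
For $z\in S$, let $\mathfrak q_z$ be the ideal of germs of $\cF$-order at least $\theta$. Let $\operatorname{mult}_z(Z)$ be the Samuel multiplicity of $\mathfrak q_z$ in $\mathcal O_{Z,z}$, extended linearly to cycles. It does not decrease when a cycle is intersected properly with the divisor of an element of $\mathfrak q_z$.

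\begin{lemma}\label{lem:mult}
We have $\operatorname{mult}_z(Z)\ge\theta^{\phi(Z)}$ for all $z\in Z$, with equality for general $z$.
\end{lemma}

\begin{proof}
Take local analytic coordinates $(u,w)$ in which the leaves are the fibres of $u$. The functions $u_i-u_i(z)$ and $(w_j-w_j(z))^\theta$ generate a reduction of $\mathfrak q_z$. Equality follows at the points where $Z$ is smooth and $u|_Z$ has constant rank.

At an arbitrary point $z_0$, choose $\dim Z$ general linear combinations of these functions. They define a map $Z\to\C^{\dim Z}$ of local degree $\operatorname{mult}_{z_0}(Z)$. For $z$ near $z_0$, the same combinations centred at $z$ define a nearby map. Its local degree at $z$ is at least $\operatorname{mult}_z(Z)$, and at most $\operatorname{mult}_{z_0}(Z)$ by conservation of number. Now take $z$ general.
\end{proof}

Fix a section $f$ of $\cL^D$. Let $B_j(t)\subset S$ be the closed set where all $j$-branches of $f$ have $\cF$-order at least $t$.

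\begin{lemma}\label{lem:cut}
Suppose that $Z\not\subset B_j(t)$ and that $t'=t+(ne+1)\theta\le D$. Then $Z\cap B_j(t')$ is covered by finitely many proper subvarieties of $Z$ of total mass at most $C\,\Phi(Z)$. The constant is independent of $f$, $j$, $t$ and $Z$.
\end{lemma}

\begin{proof}
Put $Q_i=Z\cap B_j(t+i\theta)$ for $0\le i\le ne+1$. Through a point of $Q_{ne+1}$ there is a nested chain of components of the $Q_i$, and two consecutive members must coincide. So it suffices to fix $i$ and $\delta\ge1$, and to bound the mass of the common components $Z'$ of $Q_i$ and $Q_{i+1}$ that have codimension $\delta$ in $Z$.

On the $\mathbb G_m$-torsor of $\cL$ over $S$, which is quasi-affine, fix finitely many homogeneous vector fields that generate the preimage of $\cF$. They act on sections of powers of $\cL$, and they raise the power by a bounded amount. They also act on every \'etale cover of $S$.

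Pass to a finite \'etale Galois cover on which the $j$-branches are global sections. Their derivatives of order less than $t+i\theta$ cut out the preimage of $B_j(t+i\theta)$. These derivatives lie in $\mathfrak q_z$ for every $z$ above $Q_{i+1}$. Multiplying them by monomials in $X_0,\dots,X_R$, we may take them to be sections of one bundle $\cL^{D'}$ with $D'\le CD$. They extend to the normalization of $\bar S$ in the cover, because the boundary has codimension at least two.

Intersect the preimage of $Z$ successively with $\delta$ general linear combinations of these sections. Before each step, discard the components that lie in the base locus or in the boundary. The resulting cycle has degree at most $D'^{\,\delta}$ times that of the preimage of $Z$.

Let $z$ be a general point of a component above some $Z'$. Nothing is discarded near $z$, since $Z'$ is a component of $Q_i$. So this component occurs in the cycle, with a coefficient $b$. By Lemma~\ref{lem:mult}, $b\,\theta^{\phi(Z')}\ge\theta^{\phi(Z)}$. Dividing by the degree of the cover gives
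\[ \sum_{Z'}\theta^{\phi(Z)-\phi(Z')}\deg Z'\le (CD)^\delta\deg Z ,\]
which is the required bound.
\end{proof}

\subsection{Iterating the correspondence}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Suppose that such a section $f$ exists. For $0\le j\le h$, put $t_j=1+(j+1)(ne+1)\theta$ and $A_j=B_j(t_j)$. Since $t_h\le D$, we have $x\in A_h$.

We construct finite sets $\mathscr C_j$ of relevant subvarieties such that every relevant subvariety of $A_j$ lies in a member of $\mathscr C_j$. Whenever we apply Lemma~\ref{lem:cut}, we keep only the relevant subvarieties that it produces. Applying it to $Z=S$ with $t=1$ gives $\mathscr C_0$, of total mass at most $h^CD^e$.

Given $\mathscr C_j$, let $Z$ run through the neighbours of its members.
\begin{enumerate}
\item If all neighbours of $Z$ belong to $\mathscr C_j$, put $Z$ in $\mathscr C_{j+1}$.
\item If $Z\not\subset B_{j+1}(t_j)$, put in $\mathscr C_{j+1}$ the subvarieties covering $Z\cap A_{j+1}$ given by Lemma~\ref{lem:cut}.
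\end{enumerate}

To check the covering property, let $Z_0\subset A_{j+1}$ be relevant. Its neighbours are relevant and lie in $A_j$. By the symmetry of $T$, it is contained in a neighbour $Z$ of a member of $\mathscr C_j$. Choose such a $Z$ of maximal dimension. If (2) applies to $Z$, we are done.

Otherwise each neighbour $Z'$ of $Z$ lies in $A_j$, hence in some $Z''\in\mathscr C_j$. Now $Z'$ contains a neighbour of $Z_0$, so $Z_0$ lies in a neighbour of $Z''$. Maximality forces $Z'=Z''$, and (1) applies to $Z$.

Let $\Phi_j^{(d)}$ be the total mass of the $d$-dimensional members of $\mathscr C_j$, and put $\Phi_j=\sum_d\Phi_j^{(d)}$. Proposition~\ref{prop:expand} controls the members of type (1), and Lemma~\ref{lem:cut} controls those of type (2). Thus
\begin{equation}\label{eq:rec}
\Phi_{j+1}^{(d)}\le q^{-\mu}\,\Phi_j^{(d)}+C\sum_{d'>d}\Phi_j^{(d')}.
\end{equation}
This system is triangular, so $\Phi_j\le h^Cq^{-\mu j}D^e$.

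Put $j_0=\lceil2nN^2h/\mu\rceil$, which is less than $h$. For $j\ge j_0$ we get $\Phi_j<D^{e-nN}$. By \eqref{eq:mass}, all members of $\mathscr C_j$ then have codimension greater than $nN$. So from $j_0$ on, \eqref{eq:rec} holds with $q^{-N\mu}$ in place of $q^{-\mu}$. Since $x\in A_h$, the set $\mathscr C_h$ is not empty, and
\[ 1\le\Phi_h\le h^C\,q^{-N\mu(h-j_0)}D^e .\]

If this holds for arbitrarily large $h$, then $(N-\frac12)e\ge N\mu-2nN^3$. Substituting $e=m+N-2$ and $\mu=m-N-1$ gives
\[ \tfrac m2\le 2nN^3+(N-\tfrac12)(N-2)+N(N+1)<3nN^3 .\]
This contradicts the choice of $m$.
\end{proof}

By Lemma~\ref{lem:disc}, a point $x\in\Sh_L(\Qb)$ close to $y$ with $\varpi(x)\perp Y_{\dR}$ lies in $p\B'$. We may enlarge $k$ so that $x\in S(k)$. Propositions~\ref{prop:aux} and~\ref{prop:zero} then show that $x$ is not generic. The proof of Theorem~\ref{thm:periods} is complete.

\section{Examples}

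We close by making Theorem~\ref{thm:surfaces} explicit and by showing the role of its hypotheses.

\begin{example}[Serre--Tate parameters]\label{ex:ST}
Let $A$ and $v$ be as in Theorem~\ref{thm:surfaces}. In a Frobenius eigenbasis of $T_p\bar A\otimes\Qb_p$, the logarithm of the Serre--Tate pairing is a symmetric $2\times2$ matrix $(t_{ij})$. The proof shows that
\[ t_{12}\ne0\qquad\text{and}\qquad(t_{11},t_{22})\ne(0,0).\]
The first inequality is elementary: otherwise the real multiplication of $\bar A$ would lift. The second is the new content. If it failed, a $\Qb$-linear combination of endomorphisms of $\bar A$ would preserve the Hodge filtration, while no rational non-scalar one need do so. We do not know whether $t_{11}$ and $t_{22}$ are both non-zero.
\end{example}

\begin{example}[A Jacobian]
The Jacobian of $y^2=x^5-x+1$ has geometric endomorphism ring $\Z$ \cite{Zar00}. The curve has good reduction at $3$, with $7$ points over $\mathbb F_3$ and $15$ over $\mathbb F_9$. Its Frobenius polynomial is $t^4+3t^3+7t^2+9t+9$. This polynomial is ordinary and defines a non-Galois quartic CM field, so the reduction is geometrically simple. Hence $V_3\otimes\Qb_3$ is indecomposable over every finite extension of $\Q_3$.
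\end{example}

\begin{example}[Reduction to a square]
Suppose that $k_v=\Q_p$ and that $\bar A$ is isogenous over $\mathbb F_p$ to the square of an ordinary elliptic curve. Then $V_p$ is an extension of $\chi^{\oplus2}$ by $\chi^{-1}(1)^{\oplus2}$, for an unramified character $\chi$ of infinite order. The space $\mathrm H^1(\Q_p,\chi^{-2}(1))$ is a line, so the extension class is a single $2\times2$ matrix. Changing the two bases makes this matrix diagonal, and $V_p$ decomposes. This is why squares are excluded in Theorem~\ref{thm:surfaces}.
\end{example}

\begin{example}[Mumford fourfolds]\label{ex:mumford}
Let $A$ be a non-CM member of one of Mumford's families \cite{Mum}. Then $\End(A_{\bar k})=\Z$, and $V_p\otimes\Qb_p$ is a tensor product of three planes. At an ordinary place, and after a finite extension, inertia acts through one factor only. On each of the other two, $\Gamma_v$ acts projectively through the torus containing Frobenius. So the commutant of $\Gamma_v$ has dimension at least $4$, and Theorem~\ref{thm:surfaces} does not extend to dimension four.
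\end{example}

\end{document}
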